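\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\wX}{\widetilde{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ree}{Re}
\newcommand{\heading}[1]{\medskip\noindent\textbf{#1.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{gromovconjecture}{Gromov's conjecture}
\newtheorem{innertheorem}{Theorem}
\newenvironment{maintheorem}[1]
    {\renewcommand\theinnertheorem{#1}\innertheorem}
    {\endinnertheorem}
\theoremstyle{definition}
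\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newenvironment{claim}{\par\smallskip\noindent\textbf{Claim.}\itshape}{\par}
\newenvironment{claimproof}{\par\smallskip$\rhd$}{$\lhd$\par\smallskip}

\title{Isosystolic inequalities in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a logarithm, how the constant in the isosystolic inequality for the $n$-dimensional torus grows with $n$. Every Riemannian metric of unit volume on the torus, or on any enlargeable $n$-manifold, carries a non-contractible periodic geodesic of length at most $C\sqrt{n}\log n$, where $C$ is an absolute constant. Earlier bounds were linear in $n$, and flat tori show that $\sqrt{n}$ is needed. The same bound holds for optical hypersurfaces. We deduce these results from a combinatorial theorem, which is proved by an entropy argument: if an $n$-dimensional simplicial complex has $n$ real cohomology classes of degree one with non-zero product, then one of its vertices belongs to at least $(\sqrt{n}/46)^n$ simplices of dimension $n$.
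\end{abstract}

\maketitle

\section{Introduction}

Loewner's inequality says that \textit{a Riemannian $2$-torus of unit area carries a non-contractible periodic geodesic of length at most $(4/3)^{1/4}$}. Gromov~\cite{Gromov:1983} proved that a bound of this kind holds on the $n$-torus, and indeed on every essential manifold, with a constant that depends on $n$. For flat tori the best constant is a matter for the geometry of numbers. If $\varepsilon_n$ is the volume of the Euclidean unit ball, the theorems of Minkowski and of Minkowski and Hlawka place it between $\varepsilon_n^{-1/n}$ and $2\varepsilon_n^{-1/n}$, so it is of order $\sqrt{n}$. One expects that curved metrics do no better. This would follow from a conjecture on the volumes of balls (see~\cite{Gromov:1986} and~\cite{Guth:metaphors}):

\begin{gromovconjecture}
For every Riemannian metric on the $n$-torus and every $R>0$, the universal cover contains a ball of radius $R$ and volume at least $\varepsilon_nR^n$.
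\end{gromovconjecture}

The known bounds are of order $n$. Guth~\cite{Guth:2010} obtained the constant $8n$ for tori, and Nakamura~\cite{Nakamura:2013} improved it. Nabutovsky~\cite{Nabutovsky:2022}, refining a method of Papasoglu~\cite{Papasoglu:2020}, obtained the constant $n$ for all essential manifolds. These arguments slice the manifold $n$ times. They produce a ball whose volume is roughly that of a cross-polytope, $R^n/n!$, and this falls short of the Euclidean value by a factor of about $n^{n/2}$. The order $\sqrt{n}$ is known for the stable systole (see~\cite{Gromov:1983} and~\cite{Burago-Ivanov:1995}), but the stable systole can be arbitrarily small compared with the length of every non-contractible loop.

In this paper we close the gap up to a logarithm. Our results hold for the following class of manifolds, which goes back to Gromov and Lawson~\cite{Gromov-Lawson:1983}.

\begin{definition*}
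A closed oriented Riemannian $n$-manifold is \emph{enlargeable} if, for every $\epsilon>0$, some Riemannian covering of it has a smooth $\epsilon$-Lipschitz map to the unit $n$-sphere that is constant outside a compact set and has non-zero degree.
\end{definition*}

We impose no spin condition, and the property does not depend on the metric. Tori are enlargeable. So are the closed oriented manifolds that admit a metric of non-positive curvature, and all manifolds that map to one of these with non-zero degree. In the statements below $c$ and $C$ are positive absolute constants, and $n\geq2$.

\begin{maintheorem}{I}\label{intro:I}
Every enlargeable Riemannian $n$-manifold $M$ carries a non-contractible periodic geodesic of length at most
$$
C\sqrt{n}\,\log n\;\sqrt[n]{\vol(M)} .
$$
\end{maintheorem}

In particular, the optimal isosystolic constant of the $n$-torus is $n^{1/2+o(1)}$. Theorem~\ref{intro:I} follows from Gromov's conjecture with a loss of $(C\log n)^n$, which is our next result.

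\begin{maintheorem}{II}\label{intro:II}
For every enlargeable Riemannian $n$-manifold and every $R>0$, the universal cover contains a ball of radius $R$ and volume at least
$$
\left(\frac{cR}{\sqrt{n}\,\log n}\right)^{n}.
$$
\end{maintheorem}

The missing factor $n^{n/2}$ comes from a statement in which there is no metric at all.

\begin{maintheorem}{III}\label{intro:III}
Let $X$ be a finite simplicial complex of dimension $n$. If there are $n$ classes in $H^1(X;\R)$ with non-zero cup product, then some vertex of $X$ belongs to at least $(\sqrt{n}/46)^n$ simplices of dimension $n$.
\end{maintheorem}

For example, every triangulation of the $n$-torus has such a vertex. Hadamard's inequality gives a bound of the same order for triangulations of a cube that use only its vertices. Theorem~\ref{intro:III} needs no linear structure, and we shall see that its exponent $1/2$ cannot be raised.

Our starting point was the work of \'Alvarez Paiva, Balacheff, and Tzanev~\cite{ABT} on \emph{optical hypersurfaces}, the unit co-sphere bundles of Finsler metrics that need not be reversible. They prove the sharp isosystolic inequality on the $2$-torus in this setting. In higher dimensions they find the correct order of the constant for flat metrics, while for general metrics they transfer the Riemannian bounds. As in their paper, we measure volumes in a cotangent bundle with the $n$-th power of the symplectic form. Their transfer and Theorem~\ref{intro:I} give the following

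\begin{maintheorem}{IV}\label{intro:IV}
If an optical hypersurface in the cotangent bundle of an enlargeable $n$-manifold encloses a volume $V$, then it has a periodic characteristic with non-contractible projection and action at most $C\sqrt{n}\,\log n\,\sqrt[n]{V}$.
\end{maintheorem}

We should say what is not proved here. We do not remove the factor $\log n$. Real projective spaces are not enlargeable, and our results say nothing about them. Finally, the constant in Theorem~\ref{intro:IV} is not known to be of nearly optimal order, since for flat Finsler tori it is bounded independently of $n$.

The proof of Theorem~\ref{intro:III} regards the barycentric coordinates of a point as the law of a random vertex, that is, as a noisy observation of the point. We then add more and more observations of nearly harmonic maps to the torus. Each of them enlarges the Fisher metric, but it yields enough information to pay for the added volume. Topology forces the process to reach a state in which the complex looks Euclidean to some measure, and there the entropy can be estimated.

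Several ingredients are borrowed. The balance between entropy and Fisher information is that of Stam~\cite{Stam:1959} and of the Bayesian Cram\'er--Rao inequality, and our potential is modeled on Perelman's entropy~\cite{Perelman:2002}. Adding weak Gaussian observations chosen along the way is the idea of Eldan's stochastic localization~\cite{Eldan:2013}. Harmonic maps to the circle~\cite{Stern:2022} and graph deformations of the metric~\cite{Schoen-Yau:1981} are familiar tools for scalar curvature, where the infinitesimal form of Gromov's conjecture has recently been announced for all rationally essential manifolds~\cite{OpenAI:2026}. The Fisher metric and entropy are also used by Ge~\cite{Ge:2026}, under curvature bounds, for another volume conjecture of Gromov. The passage from manifolds to complexes is Papasoglu's method, with a count of simplices due to Alpert~\cite{Alpert:2024}.

\heading{Plan of the paper}
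Section~\ref{prelims} gathers the facts we need about entropy, together with two theorems from the literature. Section~\ref{complexes} is devoted to Theorem~\ref{intro:III}. The argument is laid out in \S\ref{outline} and its three parts are proved in \S\S\ref{floor}--\ref{terminal}. Section~\ref{systolic} uses only the statement of that theorem. It contains the proof of Theorem~\ref{intro:II} in \S\ref{balls} and those of Theorems~\ref{intro:I} and~\ref{intro:IV} in \S\ref{inequalities}.

\section{A compendium of entropy and width}\label{prelims}

Throughout the paper $n'=n/(n-1)$. For the basic properties of entropy we refer to~\cite{Cover-Thomas}.

\subsection{Entropy and observations}

Let $x$ be a random point whose law $\sigma$ has density $\rho$ with respect to a reference measure. Its \emph{entropy} is $H(x)=-\int\rho\log\rho$. An \emph{observation} of $x$ is a random variable $y$ with a prescribed law given $x$. The \emph{conditional entropy} $H(x|y)$ is the average entropy of the law of $x$ given $y$, and $I(x;y)=H(x)-H(x|y)$ is the \emph{mutual information}. We shall use the following standard facts.
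\begin{enumerate}
\item The entropy of a law carried by a set of measure $A$ is at most $\log A$.
\item The entropy $H(x|y)$ is a concave function of $\sigma$, and it does not increase when a further observation is added to $y$.
\item If $\|\sigma-\sigma'\|$ is the $L^1$-distance between the densities, Pinsker's inequality gives
$$
H\Big(\frac{\sigma+\sigma'}{2}\Big)\geq\frac{H(\sigma)+H(\sigma')}{2}+\frac{\|\sigma-\sigma'\|^2}{8}.
$$
\item By Jensen's inequality, $H(x)\geq-n\log\|\rho\|_{n'}$.
\end{enumerate}

\begin{lemma}\label{gaussian}
Let $F$ be a bounded random vector and let $\xi$ be an independent standard Gaussian vector. Then $I(F;F+\xi)\leq\frac12\E|F-F_0|^2$ for every fixed vector $F_0$. If $|F-\E F|\leq a\leq1$, then
$$
I(F;F+\xi)\geq\tfrac12\E|F-\E F|^2-a^4 .
$$
\end{lemma}

\begin{proof}
The information equals $\frac12\E|F-F_0|^2-D$, where $D\geq0$ is the relative entropy of $F+\xi$ with respect to $F_0+\xi$. Take $F_0=\E F$ and let $F'$ be an independent copy of $F$. Relative entropy is at most the $\chi^2$-divergence, so
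$$
D\leq\E\exp\langle F-F_0,F'-F_0\rangle-1\leq a^4 .
$$
Here we used that the exponent has mean zero and that $e^s\leq1+s+s^2$ for $|s|\leq1$.
\end{proof}

\subsection{Positive tensors}

The next theorem extends the isoperimetric inequality from functions to fields of matrices. The divergence is taken row by row.

\begin{theorem}[Serre~\cite{Serre:2018}]\label{Serre}
Let $n\geq2$ and let $B$ be a smooth field of positive semi-definite symmetric $n\times n$ matrices.
\begin{enumerate}
\item If $B$ is compactly supported in $\R^n$, then
$$
\|(\det B)^{1/n}\|_{n'}\leq\frac{1}{n\varepsilon_n^{1/n}}\int|\Div B| .
$$
\item If $B$ is defined on the torus $\R^n/t\Z^n$ and $\Div B=0$, then
$$
\|(\det B)^{1/n}\|_{n'}\leq\frac1t\Big(\det\int B\Big)^{1/n}.
$$
\end{enumerate}
\end{theorem}

The unit ball contains a cube of side $2/\sqrt{n}$, so the constant in the first inequality is at most $1/(2\sqrt{n})$.

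\subsection{Volume and width}

We also need to know that small local volume implies small Urysohn width. The value of the constant will play no role. The statement below is a special case of the main theorem of~\cite{LLNR:2022}; see also~\cite{Papasoglu:2020}.

\begin{theorem}[Liokumovich, Lishak, Nabutovsky, and Rotman]\label{width}
There is a constant $v_n>0$ with the following property. Let $Y$ be a compact subset of a Euclidean space of any dimension. Suppose that every unit ball centered on $Y$ meets $Y$ in a set of $n$-dimensional Hausdorff measure less than $v_n$. Then $Y$ has a finite cover by relatively open sets of diameter at most $2$ such that no point lies in more than $n$ of them.
\end{theorem}

\section{Results on simplicial complexes}\label{complexes}

Let $X$ be as in Theorem~\ref{intro:III}. The product of the classes is non-zero on some $n$-cycle, so we may discard all simplices that are not faces of $n$-simplices. By multilinearity we may take the classes to be integral. They define a map from $X$ to $\T^n=\R^n/\Z^n$ that is non-zero on $H_n(\,\cdot\,;\R)$. Let $\wX\to X$ be the pullback of the covering $\R^n\to\T^n$.

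\subsection{States and their potential}

Write $b_v$ for the barycentric coordinate of a vertex $v$. We give $X$ the metric
$$
G_0=\sum_v\frac{db_v^2}{b_v}=4\sum_v\big(d\sqrt{b_v}\big)^2 ,
$$
in which each $n$-simplex is an orthant of the sphere of radius $2$. Its volume is half that of the unit $n$-sphere, and by Stirling's formula this is at most $(2\pi e/n)^{n/2}$.

Let $\U$ be the set of Lipschitz maps $u:\wX\to\R^n$ that commute with the action of $\Z^n$. It is convex and it contains maps that are affine on each simplex. Each $u\in\U$ descends to a map $X\to\T^n$ in the given homotopy class, and $du$ is an $\R^n$-valued $1$-form defined almost everywhere on $X$. We write $du^2$ for the pullback of the Euclidean metric.

\begin{definition}
A \emph{state} is a non-empty finite list of triples $(u_j,s_j,k_j)$, where $u_j\in\U$, $s_j>0$, and $k_j$ is a positive integer. Its \emph{metric}, \emph{size}, and \emph{mean map} are
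$$
G=G_0+\sum_js_j\,du_j^2,\qquad t=\Big(\sum_js_j\Big)^{1/2},\qquad \bar u=\frac{1}{t^2}\sum_js_ju_j\in\U .
$$
\end{definition}

Norms of forms are taken with respect to $G$. For an $\R^n$-valued form $\alpha$ we put $|\alpha|^2=\sum_l|\alpha_l|^2$. By convexity, the form $\beta=t\,d\bar u$ satisfies $\beta^2\leq G$. Thus its singular values are at most $1$, and $|\beta|^2\leq n$.

A state also defines an observation. Let $\Phi$ be the Lipschitz map from $X$ to a Euclidean space whose complex coordinates are
$$
\frac{\sqrt{s_j}}{2\pi k_j}\,\exp\big(2\pi\ii\,k_j\,u_{j,l}\big),\qquad 1\leq l\leq n ,
$$
where $j$ runs over the list. Given $x\in X$, choose a vertex $v$ with probability $b_v(x)$ and, independently, add a standard Gaussian vector to $\Phi(x)$ to get $w$. The observation is $y=(v,w)$. Its density is
$$
p(x,y)=b_v(x)\,\gamma\big(w-\Phi(x)\big),
$$
where $\gamma$ is the Gaussian density. We write $\E_x$ for the expectation over $y$ with $x$ fixed. The random covector
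$$
S=d_x\log p=\frac{db_v}{b_v}+\langle w-\Phi,d\Phi\rangle
$$
satisfies, for almost every $x$,
\begin{equation}\label{Fisher}
\E_x[S\otimes S]=G_0+d\Phi^2=G .
\end{equation}
In other words, $G$ is the Fisher metric of the observation. By the Cauchy--Schwarz inequality, every bounded real function $h$ of $y$ satisfies
\begin{equation}\label{CR}
\big|\E_x[hS]\big|^2\leq\E_x[h^2].
\end{equation}

A \emph{law} will mean a probability measure on $X$ with bounded density. Entropies are computed with respect to the volume of $G$.

\begin{definition}
Fix $0<\delta\leq1$. For a state and a law $\sigma$, put
$$
J(\sigma)=H(x|y)+\delta H(x),
$$
where $x$ has law $\sigma$. The \emph{potential} of the state is
$$
\Psi=\sup_\sigma J(\sigma)-\delta n\log t .
$$
For $\Lambda\geq\sqrt{n}$, the \emph{constrained energy} of $\sigma$ is
$$
E_\sigma(\Lambda)=\inf\Big\{\int|t\,du|^2\,d\sigma\ :\ u\in\U,\ |t\,du|\leq\Lambda\text{ almost everywhere}\Big\}.
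$$
\end{definition}

The function $E_\sigma$ is non-increasing. Taking $u=\bar u$ shows that it is at most $n$. We fix
$$
\Lambda_0=2\sqrt{n},\qquad\theta=1/200,
$$
and call a state \emph{terminal} if $E_\sigma(\Lambda_0)>n-\theta$ for some law $\sigma$.

\subsection{Outline of the argument}\label{outline}

The proof is a descent. The potential is bounded below, it can be lowered by a fixed amount unless the state is terminal, and it is large at terminal states. Here are the precise statements.

\begin{proposition}\label{prop:floor}
On the set of states of size at least $100$, the potential is bounded below.
\end{proposition}

\begin{proposition}\label{prop:descent}
There are numbers $t_*\geq100$ and $\kappa>0$, depending only on $n$ and $\delta$, with the following property. To every non-terminal state of size at least $t_*$ one can append a triple so that the potential decreases by at least $\kappa$.
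\end{proposition}

\begin{proposition}\label{prop:terminal}
Every terminal state satisfies $\Psi\geq-n\log11-\delta n\log22$.
\end{proposition}

Only the first of these uses the cup product. Together they give

\begin{maintheorem}{III}
Let $X$ be a finite simplicial complex of dimension $n$. If there are $n$ classes in $H^1(X;\R)$ with non-zero cup product, then some vertex of $X$ belongs to at least $(\sqrt{n}/46)^n$ simplices of dimension $n$.
\end{maintheorem}

\begin{proof}
The case $n=1$ is trivial, so let $n\geq2$. Appending a triple increases the size. Starting from a state of size at least $t_*$, Propositions~\ref{prop:floor} and~\ref{prop:descent} therefore lead to a terminal state in finitely many steps. Since the potential decreases along the way, \emph{every} state of size at least $t_*$ satisfies the inequality in Proposition~\ref{prop:terminal}.

Fix $u_0\in\U$ and $\epsilon>0$. For the metric $G_0+\epsilon^2du_0^2$, let $W_\epsilon$ be the volume of $X$ and let $A_\epsilon$ be the largest volume of the star of a vertex. Choose an integer $k\geq t_*/\epsilon$ and pass to the finite cover $\wX/k\Z^n$. It satisfies the hypothesis of the theorem and has the same stars as $X$. On this cover consider the state with the single triple $(u_0/k,\epsilon^2k^2,1)$. Its size is $\epsilon k$ and its metric is the lift of $G_0+\epsilon^2du_0^2$. For every law,
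$$
H(x|y)\leq H(x|v)\leq\log A_\epsilon\quad\text{and}\quad H(x)\leq\log(k^nW_\epsilon).
$$
It follows that
$$
-n\log11-\delta n\log22\leq\Psi\leq\log A_\epsilon+\delta\log(W_\epsilon/\epsilon^n).
$$
The two outer terms do not involve $k$. Let $\delta$ tend to zero, and then $\epsilon$. We find a star whose $G_0$-volume is at least $11^{-n}$. It contains at least $11^{-n}(n/2\pi e)^{n/2}$ simplices of dimension $n$, and $11\sqrt{2\pi e}<46$.
\end{proof}

\subsection{The potential is bounded below}\label{floor}

\begin{proof}[Proof of Proposition~\ref{prop:floor}]
Let $f:X\to\R^n/t\Z^n$ be the map induced by $t\bar u$. Choose at least $(t/40)^n$ points in this torus with mutual distances at least $20$. For each of these points $q$, let $Y_q$ be the preimage of the closed ball of radius $5$ about $q$. The sets $Y_q$ are disjoint.

A lift of the ball to $\R^n$ determines a lift of $Y_q$ to $\wX$. Using it, embed $Y_q$ in a Euclidean space by
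$$
x\longmapsto\Big(\big(2\sqrt{b_v(x)}\big)_v,\ \big(\sqrt{s_j}\,u_j(x)\big)_j\Big).
$$
Both $f$ and $\Phi$ are $1$-Lipschitz for the resulting distance on $Y_q$. By the area formula, the $n$-dimensional Hausdorff measure of this distance is the volume of $G$.

\begin{claim}
Each $Y_q$ contains a unit ball $Q_q$ for this distance, centered on $Y_q$, whose volume is at least $v_n$.
\end{claim}

\begin{claimproof}
Otherwise take the cover given by Theorem~\ref{width}, a subordinate partition of unity $(\chi_a)$, and a point $x_a$ in each member of the cover. Regard $f|_{Y_q}$ as a map to $\R^n$ and put $f'=\sum_a\chi_af(x_a)$. Then $|f'-f|\leq2$, and the image of $f'$ lies in finitely many simplices of dimension less than $n$.

Interpolate linearly between $f'$, where $|f-q|\leq3$, and $f$, where $|f-q|\geq4$. The result is a map $X\to\R^n/t\Z^n$ homotopic to $f$. Its image meets the open unit ball about $q$ only in those simplices, so it is not onto. This is impossible, because $f$ is non-zero on $H_n(\,\cdot\,;\R)$.
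\end{claimproof}

Let $\sigma_q$ be the normalized volume on $Q_q$, and let $\sigma$ be the average of these laws. For $\sigma$ we have $H(x)\geq n\log(t/40)+\log v_n$. For $\sigma_q$, the vertex $v$ carries information at most $\log\nu$, where $\nu$ is the number of vertices of $X$. By Lemma~\ref{gaussian}, $w$ adds at most $1/2$. By concavity, for $\sigma$ we have $H(x|y)\geq\log v_n-\log\nu-1/2$. Hence
$$
\Psi\geq(1+\delta)\log v_n-\log\nu-\tfrac12-\delta n\log40 .\qedhere
$$
\end{proof}

\subsection{Lowering the potential}\label{descent}

The key point is that a form of least energy cannot be predicted too well from the observation. If it could, averaging the prediction would give a form of smaller energy in the same class. We need a version of this remark for bounded functions.

Given a state, a law $\sigma$, a map $u\in\U$, and $\omega>0$ with $\omega t\in2\pi\Z$, consider the functions $f_l=\exp(\ii\omega tu_l)$ on $X$. Put
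$$
\hat f_l(y)=\E[f_l(x)\,|\,y],\qquad \V_l(\sigma)=\E|f_l-\hat f_l|^2=1-\E|\hat f_l|^2,\qquad \V=\sum_l\V_l .
$$
We choose the conditional expectations so that $|\hat f_l|\leq1$ everywhere.

\begin{lemma}\label{smoothing}
If $|t\,du|\leq\Lambda$ almost everywhere, then
$$
E_\sigma\big(2\Lambda+\sqrt{n}/\omega\big)\leq\big(1+\sqrt2\,\Lambda\omega\big)^2\,\frac{\V(\sigma)}{\omega^2}.
$$
\end{lemma}

\begin{proof}
Write $\alpha=t\,du$ and define
$$
\varphi_l(x)=\frac1\omega\,\E_x\Big[\Imm\big(\overline{f_l(x)}\,\hat f_l(y)\big)\Big].
$$
This is a smooth function of $f_l(x)$, $\Phi(x)$, and the $b_v(x)$, so it is Lipschitz on $X$. Thus $u+\varphi/t$ belongs to $\U$. Since $df_l=\ii\omega f_l\alpha_l$, differentiation gives
$$
\alpha_l+d\varphi_l=r_l\,\alpha_l+\frac1\omega\,\E_x\Big[\Imm\big(\overline{f_l}\hat f_l\big)\,S\Big],
\qquad r_l(x)=\E_x\Big[1-\Ree\big(\overline{f_l}\hat f_l\big)\Big].
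$$
We have $0\leq r_l\leq2$ and $\int r_l\,d\sigma=\V_l$, so $\int r_l^2\,d\sigma\leq2\V_l$. Moreover, $|\Imm(\overline{f_l}\hat f_l)|$ is at most $1$ and at most $|f_l-\hat f_l|$. Applying~\eqref{CR} to the second term, we obtain
$$
|\alpha_l+d\varphi_l|\leq2|\alpha_l|+\frac1\omega
\quad\text{and}\quad
\|\alpha_l+d\varphi_l\|_{L^2(\sigma)}\leq\Big(\sqrt2\,\Lambda+\frac1\omega\Big)\sqrt{\V_l}.
$$
The first inequality shows that $u+\varphi/t$ competes in the definition of $E_\sigma(2\Lambda+\sqrt{n}/\omega)$. The second bounds its energy.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
Put
$$
\eta=\frac{\delta\theta}{12n},\qquad j_*=\lceil1/\eta\rceil,\qquad\Lambda_{j+1}=\Big(2+\frac{2\sqrt{n}}{\eta}\Big)\Lambda_j,
$$
and let $t_*=\max(100,4\pi\Lambda_{j_*}/\eta)$. In this proof, $K$ denotes constants that depend only on $n$ and $\delta$. Let $s>0$ be small, and let $J^*$ be the supremum of $J$ for the given state. Choose a law $\sigma$ with $J(\sigma)\geq J^*-s^2$.

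\smallskip
\textit{First step: the new triple.}
Since $0\leq E_\sigma\leq n$, there is an index $j<j_*$ with $E_\sigma(\Lambda_j)-E_\sigma(\Lambda_{j+1})\leq n\eta$. Choose $u\in\U$ such that $\alpha=t\,du$ satisfies
$$
|\alpha|\leq\Lambda_j\quad\text{and}\quad\int|\alpha|^2\,d\sigma\leq E_\sigma(\Lambda_j)+n\eta .
$$
As $t\geq t_*$, there is a positive integer $k$ such that $\omega=2\pi k/t$ lies between $\eta/(2\Lambda_j)$ and $\eta/\Lambda_j$. Lemma~\ref{smoothing} gives
$$
\frac{\V(\sigma)}{\omega^2}\geq\frac{E_\sigma(\Lambda_{j+1})}{(1+\sqrt2\,\eta)^2}\geq E_\sigma(\Lambda_j)-4n\eta .
$$
For any law $\sigma'$, define
$$
\Gamma(\sigma')=(1+\delta)\int|\alpha|^2\,d\sigma'-\frac{\V(\sigma')}{\omega^2}.
$$
The state is not terminal, so $E_\sigma(\Lambda_j)\leq n-\theta$. Consequently,
\begin{equation}\label{Gamma}
\Gamma(\sigma)\leq\delta E_\sigma(\Lambda_j)+6n\eta\leq\delta\Big(n-\frac\theta2\Big).
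\end{equation}
We append the triple $(u,st^2,k)$. The metric becomes $G+s\alpha^2$ and the size becomes $t\sqrt{1+s}$. The observation acquires one more component, namely $(\sqrt{s}/\omega)(f_1,\dots,f_n)$ plus independent Gaussian noise.

\smallskip
\textit{Second step: the effect on a fixed law.}
Let $\sigma'$ be any law. The volume density is multiplied by at most $\exp(s|\alpha|^2/2)$. This raises each of $H(x)$ and $H(x|y)$ by at most $\frac s2\int|\alpha|^2d\sigma'$. On the other hand, apply Lemma~\ref{gaussian} conditionally on $y$, with $a^2=4sn/\omega^2$. It shows that the new component lowers the conditional entropy by at least $s\V(\sigma')/(2\omega^2)-Ks^2$. Therefore
\begin{equation}\label{fixed}
J_{\mathrm{new}}(\sigma')\leq J(\sigma')+\frac s2\,\Gamma(\sigma')+Ks^2 .
\end{equation}

\smallskip
\textit{Third step: the effect on the supremum.}
Write $d=\|\sigma-\sigma'\|$. The number $\V_l(\sigma')$ is the infimum, over all functions $h(y)$ with $|h|\leq1$, of the integral of $\E_x|f_l-h|^2$ against $\sigma'$. These integrands lie between $0$ and $4$. As $\alpha$ is bounded too, we get $\Gamma(\sigma')\leq\Gamma(\sigma)+Kd$.

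Next, the concavity of $H(x|y)$ and the strong concavity of $H(x)$ give
$$
J^*\geq J\Big(\frac{\sigma+\sigma'}{2}\Big)\geq\frac{J(\sigma)+J(\sigma')}{2}+\frac{\delta d^2}{8},
$$
so that $J(\sigma')\leq J^*+s^2-\delta d^2/4$. Insert both estimates in~\eqref{fixed} and maximize over $d$. By~\eqref{Gamma},
$$
\sup J_{\mathrm{new}}\leq J^*+\frac{\delta s}{2}\Big(n-\frac\theta2\Big)+Ks^2 .
$$
Meanwhile $\delta n\log t$ has increased by $\frac{\delta n}{2}\log(1+s)$. The potential has therefore decreased by at least $\delta\theta s/4-Ks^2$. It remains to fix a small enough $s$, depending only on $n$ and $\delta$.
\end{proof}

\subsection{Terminal states}\label{terminal}

In a terminal state the mean map is nearly harmonic and nearly isometric, as seen by $\sigma$. We shall replace it by an exactly harmonic map and apply Serre's inequalities.

\begin{proof}[Proof of Proposition~\ref{prop:terminal}]
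Let $\sigma$ be a law with $E_\sigma(\Lambda_0)>n-\theta$.

\smallskip
\textit{First step: a harmonic map.}
Let $\mathcal W$ be the space of continuous functions on $X$ that are of class $W^{1,2n}$ on each $n$-simplex. For $\lambda>0$ consider the convex functional
$$
\mathcal E_\lambda(\alpha)=\int|\alpha|^2\,d\sigma+\lambda\int\big(|\alpha|-\Lambda_0\big)_+^{2n}\,d\vol_G
$$
on the forms $\alpha=\beta+d\varphi$ with $\varphi\in\mathcal W^n$. It is coercive modulo locally constant functions, so it has a minimizer. The minimum is at most $\mathcal E_\lambda(\beta)\leq n$. As $\lambda\to\infty$, a subsequence of minimizers converges weakly to a form bounded by $\Lambda_0$, and this form is $t\,du$ for some $u\in\U$. By lower semi-continuity we can fix $\lambda$ so that the minimizer $\alpha$ satisfies $\mathcal E_\lambda(\alpha)>n-\theta$.

The Euler--Lagrange equation is
\begin{equation}\label{harmonic}
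\int\langle\alpha_l,d\chi\rangle\,dm=0\qquad(\chi\in\mathcal W,\ 1\leq l\leq n),
\end{equation}
where $m=\sigma+\mu$ and $\mu$ is a finite positive measure with a density, carried by the set where $|\alpha|\geq\Lambda_0$. Taking $\chi=\varphi_l$ and summing over $l$ gives $\int|\alpha|^2dm=\int\langle\alpha,\beta\rangle\,dm$. Hence
$$
4n\,\mu(X)\leq\int|\alpha|^2\,dm\leq\int|\beta|^2\,dm\leq n\big(1+\mu(X)\big).
$$
It follows that
\begin{equation}\label{mass}
m(X)\leq\frac43,\qquad\int|\alpha|^2\,dm\leq\frac{4n}{3},\qquad\int|\alpha|\,dm\leq\frac{4\sqrt{n}}{3}.
\end{equation}

\begin{claim}
There is a set $\Omega$ with $\sigma(\Omega)\geq1/2$ on which all $n$ singular values of $\alpha$ lie between $1/2$ and $2$.
\end{claim}

\begin{claimproof}
Comparing $\alpha$ with $(\alpha+\beta)/2$, we find
$$
\int|\alpha-\beta|^2\,d\sigma\leq2\big(\mathcal E_\lambda(\beta)-\mathcal E_\lambda(\alpha)\big)<2\theta .
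$$
We also have $\int(n-|\beta|^2)\,d\sigma<\theta$, and this integrand is non-negative. By Markov's inequality, the set $\Omega$ where $n-|\beta|^2\leq4\theta$ and $|\alpha-\beta|^2\leq8\theta$ has measure at least $1/2$. On it the singular values of $\beta$ lie between $\sqrt{0.98}$ and $1$, and $|\alpha-\beta|\leq0.2$.
\end{claimproof}

Let $U=t\bar u+\varphi$. It is a map from $\wX$ to $\R^n$ with $dU=\alpha$, and it descends to a map $X\to\R^n/t\Z^n$. On the closed star of a vertex, which is contractible, we regard it as a map to $\R^n$ by choosing a lift. The matrix $A=(\langle\alpha_l,\alpha_{l'}\rangle)$ is positive semi-definite everywhere, and $A\geq\frac14\mathrm{Id}$ on $\Omega$.

We shall estimate $J(\sigma')$, where $\sigma'$ is $\sigma$ conditioned on $\Omega$. Suppose that a law carried by $\Omega$ has density $\rho_0$ and that its image under $U$ has density $\rho$. The area formula gives $\rho_0\leq2^n\rho\circ U$ almost everywhere on $\Omega$. The entropy of the law is therefore at least
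\begin{equation}\label{pushforward}
-n\log\big(2\|\rho\|_{n'}\big).
\end{equation}

\smallskip
\textit{Second step: the conditional entropy.}
Fix $y=(v,w)$ and write $p_y=p(\cdot,y)$. This Lipschitz function vanishes outside the open star of $v$. Consider the compactly supported measures on $\R^n$
$$
B_y=U_*(Ap_y\,m)\quad\text{and}\quad\rho_y=U_*(p_y\,\sigma|_\Omega),
$$
which satisfy $B_y\geq\frac14\rho_y\mathrm{Id}$. Apply~\eqref{harmonic} with $\chi=p_y\,\zeta(U)$, where $\zeta$ is a test function on $\R^n$. It shows that $\Div B_y$ is the image under $U$ of the vector-valued measure $\langle\alpha,dp_y\rangle\,m$. We mollify $B_y$, apply the first part of Theorem~\ref{Serre}, and pass to the limit. Thus $\rho_y$ has a density, and
$$
\|\rho_y\|_{n'}\leq\frac{2}{\sqrt{n}}\int|\langle\alpha,dp_y\rangle|\,dm .
$$
By~\eqref{Fisher}, $\int|\langle\alpha,dp_y\rangle|\,dy=\E_x|\langle\alpha,S\rangle|\leq|\alpha|$. Together with~\eqref{mass}, this gives
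$$
\int\|\rho_y\|_{n'}\,dy\leq\frac83 .
$$
Put $P(y)=\int_\Omega p_y\,d\sigma$. Under $\sigma'$, the observation has density $P/\sigma(\Omega)$, and the law of $U(x)$ given $y$ has density $\rho_y/P(y)$. By~\eqref{pushforward} and Jensen's inequality,
$$
H(x|y)\geq-n\log\Big(\frac{2}{\sigma(\Omega)}\int\|\rho_y\|_{n'}\,dy\Big)\geq-n\log\frac{32}{3}.
$$

\smallskip
\textit{Third step: the total entropy.}
On the torus $\R^n/t\Z^n$, let $B=U_*(A\,m)$ and $\rho=U_*(\sigma|_\Omega)$. Equation~\eqref{harmonic} with $\chi=\zeta(U)$ shows that $\Div B=0$. By~\eqref{mass} and the inequality of arithmetic and geometric means, $(\det\int B)^{1/n}\leq4/3$. Since $B\geq\frac14\rho\,\mathrm{Id}$, the second part of Theorem~\ref{Serre} gives, after mollification, $\|\rho\|_{n'}\leq16/(3t)$. By~\eqref{pushforward}, the law $\sigma'$ satisfies
$$
H(x)\geq n\log t-n\log\frac{64}{3}.
$$
The last two steps show that $J(\sigma')-\delta n\log t\geq-n\log11-\delta n\log22$.
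\end{proof}

\section{Systolic geometry of enlargeable manifolds}\label{systolic}

We now turn a bound on the volumes of balls into a bound on the stars of a simplicial complex. Balls are open, and all distances are measured in the ambient manifold.

\subsection{From volumes to nerves}

The first half of the next proof follows Papasoglu~\cite{Papasoglu:2020} and Alpert~\cite{Alpert:2024}. Their argument controls balls that are smaller than the members of the cover. We need to control the members themselves, and this is where the logarithm enters.

\begin{lemma}\label{nerve}
Let $Z$ be a closed submanifold of dimension $m\geq1$ in a complete Riemannian manifold. Given $r>0$, put
$$
A=\sup_{x\in Z}\vol_m\big(Z\cap B(x,11r)\big),\qquad N=\big\lceil(m+1)\log_2(m+1)\big\rceil .
$$
If $A\leq r^m$, then $Z$ has a finite open cover by sets of diameter at most $7r$ with the following properties. Its nerve has dimension at most $m$, and each vertex of the nerve belongs to at most $2^{m+1}(6N/r)^mA$ simplices of dimension $m$.
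\end{lemma}

\begin{proof}
By a \emph{tiling} we mean a finite sequence of compact smooth domains $D_1,D_2,\ldots$ in $Z$, of diameter at most $7r$, whose interiors cover $Z$. Its \emph{cells} are the disjoint open sets $\operatorname{int}D_a\setminus\bigcup_{b<a}D_b$. Its \emph{wall} is the complement of the cells, which lies in the union of the boundaries $\partial D_a$. Several tilings are in \emph{general position} if the boundaries of all their domains have normal crossings. By Sard's theorem, another tiling can always be added to a family in general position.

Fix a small $\epsilon>0$ and put $Z_m=Z$. We choose $m$ tilings in general position, one after another. If $W_j$ is the wall of the $j$-th tiling, we put $Z_{m-j}=Z_{m-j+1}\cap W_j$. We choose this tiling so that the $(m-j)$-dimensional volume of $Z_{m-j}$ is within $\epsilon$ of its infimum over all possible choices. The set $Z_0$ is finite.

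\begin{claim}
Let $h:Z\to[0,1]$ be $L$-Lipschitz, with $L\leq3/r$ and with support of diameter at most $6r$. If $\epsilon$ is small enough in terms of $m$ and $r$, then for every integer $k$ with $m<k\leq N$,
\begin{equation}\label{trace}
\sum_{p\in Z_0}h(p)^k\leq(kL)^m\int_Zh^{k-m}+2^{-N-1}.
\end{equation}
\end{claim}

\begin{claimproof}
Let $\varphi:Z\to[0,1]$ be smooth, with support of diameter at most $7r$. For almost every $s>0$ we may put the domain $D=\{\varphi\geq s\}$ at the head of the $j$-th tiling without losing general position. The new wall lies in $\partial D\cup(W_j\setminus D)$. Writing $i=m-j+1$, we get
$$
\vol_{i-1}(Z_{i-1}\cap D)\leq\vol_{i-1}(Z_i\cap\partial D)+\epsilon .
$$
Integrating over $s$ and using the coarea formula gives
$$
\int_{Z_{i-1}}\varphi\leq\int_{Z_i}|\nabla\varphi|+\epsilon .
$$
Apply this to the powers of smooth approximations of $h$. In the limit, for every integer $l\geq2$,
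$$
\int_{Z_{i-1}}h^l\leq lL\int_{Z_i}h^{l-1}+\epsilon .
$$
Using this inequality $m$ times proves~\eqref{trace}.
\end{claimproof}

In particular, take $p\in Z_0$, $h=(1-d(p,\cdot)/r)_+$, and $k=m+1$. We obtain
\begin{equation}\label{thick}
\vol_m\big(Z\cap B(p,r)\big)\geq\frac12\Big(\frac{r}{m+1}\Big)^m .
\end{equation}

\begin{claim}
A subset $K$ of $Z$ of diameter at most $7r$ contains at most $2(6N/r)^mA$ points of $Z_0$.
\end{claim}

\begin{claimproof}
We may assume that $Z_0\cap K$ is not empty. Let $P$ be a maximal subset of it with mutual distances at least $2r$. The balls of radius $r$ about the points of $P$ are disjoint and lie in one ball of radius $11r$. By~\eqref{thick} and the assumption on $A$, we have $\#P\leq2(m+1)^m\leq2^N$.

For $q\in P$, put
$$
g_q=\Big(3-\frac{d(q,\cdot)}{r}\Big)_+,\qquad g=\Big(\sum_qg_q^N\Big)^{1/N},\qquad h_q=\frac{g_q}{\max(1,g)} .
$$
The function $g$ is $(2/r)$-Lipschitz because $(\#P)^{1/N}\leq2$. Hence each $h_q$ is $(3/r)$-Lipschitz. The sum $\sum_qh_q^N$ is at most $1$ everywhere, and it equals $1$ on $Z_0\cap K$ by the maximality of $P$. By H\"older's inequality, $\sum_qh_q^{N-m}\leq(\#P)^{m/N}\leq2^m$. All the $h_q$ are supported in one ball of radius $11r$. Summing~\eqref{trace} over $q$, with $k=N$, gives
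$$
\#(Z_0\cap K)\leq(6N/r)^mA+\tfrac12 .
$$
The claim follows, since the left side is at least $1$.
\end{claimproof}

By general position, a point $p\in Z_0$ lies on the boundary of exactly one domain from each tiling. So it has a small neighborhood $O_p$ that meets at most two cells of each tiling, and only cells whose closures contain $p$. We take these neighborhoods to be disjoint and of diameter at most $r$.

The sets $O_p$ and the non-empty cells of the $m$ tilings cover $Z$. They form $m+1$ families of disjoint sets, so the nerve has dimension at most $m$. An $m$-simplex of the nerve consists of one set $O_p$ and one cell from each tiling. At most $2^m$ such simplices correspond to a given $p$, and $p$ lies in the closure of every set in the simplex. The last claim, applied to these closures, finishes the proof.
\end{proof}

\begin{proposition}\label{submanifold}
Let $Z$, $m$, $r$, and $A$ be as in the first sentence of Lemma~\ref{nerve} and the display that follows it, and let $Z$ be oriented. Let $\vartheta_1,\dots,\vartheta_m$ be closed $1$-forms that are defined and exact on every ambient ball of radius $22r$ centered on $Z$. If $\int_Z\vartheta_1\wedge\dots\wedge\vartheta_m\neq0$, then
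$$
A\geq\left(\frac{cr}{\sqrt{m}\,\log(m+1)}\right)^m .
$$
\end{proposition}

\begin{proof}
We may assume that $A\leq r^m$ and take the cover given by Lemma~\ref{nerve}. For each member $O$, choose a point $x_O\in O$ and a primitive $f_O$ of $\vartheta_l$ on $B(x_O,22r)$. If $O$ meets $O'$, both primitives are defined on the connected ball $B(x_{O'},8r)$, which contains $O'$. Their difference is therefore constant on $O\cap O'$.

These constants form a $1$-cocycle on the nerve. Its class pulls back to that of $\vartheta_l$, up to sign, under the canonical map from $Z$ to the nerve. So the nerve has $m$ classes of degree one with non-zero product. Theorem~\ref{intro:III} now gives
$$
\Big(\frac{\sqrt{m}}{46}\Big)^m\leq2^{m+1}\Big(\frac{6N}{r}\Big)^mA,
$$
and $N\leq Cm\log(m+1)$.
\end{proof}

\noindent\textit{Remark.} Let $Z$ be a flat $m$-torus with large injectivity radius. For large $m$ we have $A=\varepsilon_m(11r)^m\leq r^m$. The construction then gives a complex that satisfies the hypothesis of Theorem~\ref{intro:III} and has at most $(C\sqrt{m}\log m)^m$ top simplices at each vertex. Thus the exponent $1/2$ in that theorem is optimal.

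\subsection{Volumes of balls}\label{balls}

For a torus we could apply Proposition~\ref{submanifold} directly to a large finite cover. For an enlargeable manifold we first find a hypersurface that maps to a torus, as is usual in the study of scalar curvature.

\begin{maintheorem}{II}
For every enlargeable Riemannian $n$-manifold and every $R>0$, the universal cover contains a ball of radius $R$ and volume at least
$$
\left(\frac{cR}{\sqrt{n}\,\log n}\right)^{n}.
$$
\end{maintheorem}

\begin{proof}
Embed the band $\T^{n-1}\times[-3,3]$ in the unit $n$-sphere. Extend its last coordinate to a continuous function $\tau$ on the sphere, equal to $3$ and $-3$ on the two components of the complement.

Choose a covering $\widehat M$ and a map $F$ from it to the sphere as in the definition of enlargeability. After a rotation, the value of $F$ outside a compact set lies where $\tau=3$. We take the Lipschitz constant of $F$ so small that two conditions hold for every ball of radius $R$ in $\widehat M$. First, $\tau\circ F$ varies by less than $1/2$ on the ball. Second, if $|\tau\circ F|\leq1$ at its center, then $F$ maps it into a contractible open subset of the band. Let $V$ be the largest volume of a ball of radius $R$ in $\widehat M$. It is attained, because the base is compact.

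Consider the compact smooth domains $E\subset\widehat M$ such that
$$
\{\tau\circ F\leq-1\}\subset\operatorname{int}E\quad\text{and}\quad E\subset\{\tau\circ F<1\}.
$$
Choose one whose boundary $Z$ has area within $V/R$ of the infimum.

\begin{claim}
Every ball of radius $R/2$ meets $Z$ in a set of area at most $8V/R$.
\end{claim}

\begin{claimproof}
Let $x$ be the center. Take a smooth $2$-Lipschitz function within $R/100$ of the distance from $x$, and consider its sublevel sets for levels between $0.6R$ and $0.9R$. By the coarea formula, one of them is a smooth domain $D$ whose boundary is transverse to $Z$ and has area less than $7V/R$. It satisfies $B(x,R/2)\subset D\subset B(x,R)$.

If $\tau(F(x))\leq0$, add $D$ to $E$. Otherwise, remove the interior of $D$ from $E$. After rounding the corners we have another admissible domain. Its boundary has lost $Z\cap D$ and gained at most $\partial D$, up to an arbitrarily small error. The claim follows from the choice of $E$.
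\end{claimproof}

The hypersurface $Z$ is homologous, within the preimage of the band, to the preimage of a regular level of $\tau$. It therefore maps to $\T^{n-1}$ with degree $\pm\deg F\neq0$. The pullbacks of the coordinate forms of $\T^{n-1}$ are exact on the balls of radius $R$ centered on $Z$. Proposition~\ref{submanifold}, with $m=n-1$ and $r=R/22$, gives
$$
\frac{8V}{R}\geq\left(\frac{cR}{22\sqrt{n}\,\log n}\right)^{n-1}.
$$
After decreasing $c$, this is the required bound for a ball in $\widehat M$. That ball is the image of a ball of the same radius in the universal cover, whose volume is at least as large.
\end{proof}

\subsection{Isosystolic inequalities}\label{inequalities}

Let $\sys(M)$ be the least length of a non-contractible loop in $M$. It is attained by a periodic geodesic.

\begin{maintheorem}{I}
Every enlargeable Riemannian $n$-manifold $M$ carries a non-contractible periodic geodesic of length at most
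$$
C\sqrt{n}\,\log n\;\sqrt[n]{\vol(M)} .
$$
\end{maintheorem}

\begin{proof}
By Theorem~\ref{intro:II} the universal cover has infinite volume, so $M$ is not simply connected. A ball of radius $\sys(M)/2$ in the universal cover projects injectively to $M$, so its volume is at most $\vol(M)$. Apply Theorem~\ref{intro:II} with this radius.
\end{proof}

\begin{maintheorem}{IV}
If an optical hypersurface in the cotangent bundle of an enlargeable $n$-manifold encloses a volume $V$, then it has a periodic characteristic with non-contractible projection and action at most $C\sqrt{n}\,\log n\,\sqrt[n]{V}$.
\end{maintheorem}

\begin{proof}
We use the comparison in~\cite[\S4.4]{ABT}, which rests on the Rogers--Shephard inequality and on the bound for the outer volume ratio of a symmetric convex body. Suppose that $\sys\leq K\sqrt[n]{\vol}$ for all Riemannian metrics on a closed $n$-manifold. The comparison states that every Finsler metric on it, whose unit co-sphere bundle encloses a volume $V$, then satisfies
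$$
\sys\leq\frac K2\binom{2n}{n}^{1/n}\sqrt[n]{V}\leq2K\sqrt[n]{V}.
$$
Take for $K$ the constant in Theorem~\ref{intro:I}. A shortest non-contractible loop lifts to a periodic characteristic whose action is its length.
\end{proof}

We end by locating the two limitations of the method. The factor $\log n$ arises only in Lemma~\ref{nerve}, where the exponent $N$ must be as large as the logarithm of the number of separated points in a ball. Classes of degree one with real coefficients are needed in Theorem~\ref{intro:III}. Its conclusion fails for cohomology with coefficients in $\Z/2\Z$: in the barycentric subdivision of a cross-polytope the stars are large, but the boundary of the cross-polytope itself has only $2^{n}$ top simplices at each vertex, and its antipodal quotient is a cell structure on real projective $n$-space. A version for projective spaces would therefore have to use the length of the shortest non-contractible edge path.

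\begin{thebibliography}{99}

\bibitem{Alpert:2024} H.~Alpert, \emph{Growth in the universal cover under large simplicial volume}, preprint, 2024.

\bibitem{ABT} J.C.~\'Alvarez Paiva, F.~Balacheff, and K.~Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. \textbf{301} (2016), 934--972; arXiv:1308.5522.

\bibitem{Burago-Ivanov:1995} D.~Burago and S.~Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. \textbf{5} (1995), 800--808.

\bibitem{Cover-Thomas} T.M.~Cover and J.A.~Thomas, \emph{Elements of information theory}, 2nd ed., Wiley, 2006.

\bibitem{Eldan:2013} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{Ge:2026} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem{Gromov:1983} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.

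\bibitem{Gromov:1986} M.~Gromov, \emph{Large Riemannian manifolds}, Curvature and topology of Riemannian manifolds, Lecture Notes in Math., vol. 1201, Springer, 1986, pp.~108--121.

\bibitem{Gromov-Lawson:1983} M.~Gromov and H.B.~Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES \textbf{58} (1983), 83--196.

\bibitem{Guth:metaphors} L.~Guth, \emph{Metaphors in systolic geometry}, Proceedings of the International Congress of Mathematicians, vol. II, 2010, pp.~745--768.

\bibitem{Guth:2010} L.~Guth, \emph{Systolic inequalities and minimal hypersurfaces}, Geom. Funct. Anal. \textbf{19} (2010), 1688--1692.

\bibitem{LLNR:2022} Y.~Liokumovich, B.~Lishak, A.~Nabutovsky, and R.~Rotman, \emph{Filling metric spaces}, Duke Math. J. \textbf{171} (2022), 595--632.

\bibitem{Nabutovsky:2022} A.~Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. \textbf{26} (2022), 3123--3142.

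\bibitem{Nakamura:2013} K.~Nakamura, \emph{On isosystolic inequalities for $T^n$, $RP^n$, and $M^3$}, preprint, 2013.

\bibitem{OpenAI:2026} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{Papasoglu:2020} P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. \textbf{30} (2020), 574--587.

\bibitem{Perelman:2002} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Schoen-Yau:1981} R.~Schoen and S.-T.~Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{Serre:2018} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{Stam:1959} A.J.~Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control \textbf{2} (1959), 101--112.

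\bibitem{Stern:2022} D.~Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. \textbf{122} (2022), 259--269.

\end{thebibliography}

\end{document}
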